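\documentclass[a4paper,12pt]{amsproc}

\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

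\begin{document}

\title[]{The transcendence of mock modular forms associated to non-CM newforms of weight $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a normalized newform and $F^{+}=\sum a^{+}(n)q^{n}$ a mock modular form that is good for $g$. Bruinier, Ono, and Rhoades proved that the $a^{+}(n)$ are algebraic if $g$ has complex multiplication, and transcendental coefficients are expected in all other cases. We confirm this for every newform of weight $2$, with any level, character and Hecke field: if $g$ does not have complex multiplication, then $a^{+}(n)$ is transcendental for exactly those $n\geq1$ with $a_{g}(n)\neq0$. We also prove, in weight $0$, the conjecture of Ehlen, Li, and Schwagenscheidt on the shadows of mock modular forms with algebraic coefficients. Both results come from a transcendence theorem for periods of Hodge structures of K3 type over totally real fields.
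\end{abstract}

\maketitle

\section{Introduction}
Through the work of S. Zwegers \cite{Zw} and of J. H. Bruinier and J. Funke \cite{BF}, Ramanujan's mock theta functions became part of the theory of harmonic Maass forms. Such a form $F$ of weight $2-k$ has a holomorphic part $F^{+}=\sum a^{+}(n)q^{n}$, called a mock modular form, and a shadow $\xi_{2-k}(F)$, which is a cusp form of weight $k$. Ramanujan's examples have integer coefficients. For most shadows, however, the coefficients appear to be transcendental.

J. H. Bruinier, K. Ono, and R. C. Rhoades \cite{BOR} attached to each normalized newform $g=\sum a_{g}(n)q^{n}$ the harmonic Maass forms that are \emph{good} for $g$ (cf. Definition \ref{good}). They showed that all coefficients of such an $F^{+}$ lie in $F_{g}(a^{+}(1))$, where $F_{g}$ is the Hecke field, and that $a^{+}(1)$ is algebraic when $g$ has complex multiplication (CM). They expected transcendence in general. S. Ehlen, Y. Li, and M. Schwagenscheidt \cite[Conjecture 1.5]{ELS} made this precise. In integral weight, they conjectured that a mock modular form on a congruence subgroup can have algebraic coefficients only if its shadow is a linear combination of binary theta series.

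L. Candelori \cite{Ca} and T. J. Fonseca \cite{Fo} interpreted these coefficients in de Rham cohomology, and their work shows where the difficulty lies. If $g$ has weight $2$ and $F_{g}=\Q$, the number in question is essentially
\begin{align}\label{sv}
\frac{\overline{\omega}_{1}\eta_{2}-\overline{\omega}_{2}\eta_{1}}{\omega_{1}\overline{\omega}_{2}-\overline{\omega}_{1}\omega_{2}},
\end{align}
where $\omega_{i}$ and $\eta_{i}$ are the periods and quasi-periods of the elliptic curve of $g$. N. Katz \cite{Ka} had already asked in 1976 whether the algebraicity of \eqref{sv} forces complex multiplication. This is a question about a \emph{quadratic} relation between periods. The theorems of D. Masser \cite{Ma} and of A. Huber and G. W\"ustholz \cite{HW} control only linear relations.

We solve the problem for all shadows of weight $2$.

\begin{thm}\label{main1}
Let $g\in S_{2}(\Gamma_{0}(N),\chi)$ be a normalized newform without complex multiplication, and let $F$ be good for $g$. For $n\geq1$, the coefficient $a^{+}(n)$ is transcendental if and only if $a_{g}(n)\neq0$. In particular, $a^{+}(1)$ is transcendental.
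\end{thm}

\begin{thm}\label{main2}
Let $F$ be a harmonic Maass form of weight $0$ on a congruence subgroup. If all coefficients of $F^{+}$ are algebraic, then $\xi_{0}(F)$ is a linear combination of forms $g(r\tau)$, where $r\in\Q_{>0}$ and $g$ is a newform of weight $2$ with complex multiplication.
\end{thm}

CM newforms are combinations of binary theta series, so Theorem \ref{main2} is the weight $0$ case of the conjecture stated above. Our method does not reach shadows of weight greater than $2$.

We deduce both theorems from the following result, whose terms are explained in Definition \ref{K3}. The class $\lambda$ may lie anywhere in the Hodge filtration, and only one real embedding of $E$ enters the period $(\lambda,\gamma)$. We need both features to treat an arbitrary Hecke field.

\begin{thm}\label{main3}
Let $E\subset\R$ be a totally real number field and $V$ an $E$-structure of K3 type over $\Qb$. Assume that, for some prime $\fl$ of $E$, every sufficiently small open subgroup of $\Gal(\Qb/\Q)$ acts irreducibly on $V_{\fl}$. Then $(\lambda,\gamma)$ is transcendental for all nonzero $\lambda\in V_{\dR}$ and all nonzero $\gamma\in V$.
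\end{thm}

The proof runs as follows. If $a^{+}(1)$ is algebraic, then so is the Hodge decomposition of the $g$-eigenspace in the cohomology of the modular curve. This gives a relation $(\lambda,\gamma)=0$ in the adjoint Hodge structure $V$ of $g$, with $\gamma$ induced by complex conjugation. We add to $V$ a large constant quadratic space $L$. Then $\lambda$ becomes an algebraic point of a flat vector bundle over the Shimura variety of $\Spin(V\oplus L)$. The relation says that $\lambda$ is fixed by the rational subgroup $H=\Spin(E\gamma\oplus L)$, so each horizontal leaf through a Hecke translate of $\lambda$ passes through many other translates.

Siegel's lemma provides a section which vanishes to high order along the leaves at the translates of one level. Equidistribution in an arithmetic quotient of $H$ and a Schwarz lemma show that it is very small at most translates of the next level, and Liouville's inequality makes it vanish there. The group $H$ raises the level only in the direction of $\gamma$; the Galois action supplies the other directions. Repeating this step indefinitely, we find too many zeros.

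The extrapolation is modelled on Baker's method \cite{Ba}, with Hecke translates in place of division points. Hecke orbits enter a transcendence proof in \cite{BDGP}, and Z. Gao, E. Ullmo, and A. Yafaev \cite{GUY} proposed to study quadratic period relations on Shimura varieties. The Kuga--Satake construction is applied to periods in \cite{BC}. The use of Lelong numbers in Schwarz lemmas is due to E. Bombieri \cite{Bo}, and the way we derive equidistribution from mixing follows \cite{EM} and \cite{COU}.

\section{Harmonic Maass forms and de Rham cohomology}
This section translates the algebraicity of $F^{+}$ into a property of a cohomology class. The material is known in substance; see \cite{BOR}, \cite{Ca}, \cite{Fo} and \cite{GKO}. Throughout, $\Qb$ is a subfield of $\C$ and $q=e^{2\pi i\tau}$.

A \emph{harmonic Maass form of weight $0$} on a congruence subgroup is an invariant harmonic function $F$ on the upper half-plane which, at each cusp, differs from a polynomial in the inverse of the local parameter by an exponentially decaying function. That polynomial is its principal part. We have
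\begin{align*}
F=F^{+}+F^{-},\qquad F^{+}=\sum_{n\gg-\infty}a^{+}(n)q^{n},\qquad F^{-}=\sum_{n>0}a^{-}(n)\overline{q}^{\,n},
\end{align*}
and $\xi_{0}(F):=2i\,\overline{\partial F/\partial\overline{\tau}}$ is a cusp form of weight $2$.

\begin{dfn}[\cite{BOR}]\label{good}
Let $g\in S_{2}(\Gamma_{0}(N),\chi)$ be a normalized newform. A harmonic Maass form $F$ of weight $0$ on $\Gamma_{1}(N)$ with character $\overline{\chi}$ is \emph{good} for $g$ if its principal part at $\infty$ lies in $F_{g}[q^{-1}]$, its principal parts at the other cusps of $\Gamma_{0}(N)$ are constant, and $\xi_{0}(F)=g/\|g\|^{2}$.
\end{dfn}

We use the model of $X_{1}(N)$ over $\Q$ on which $\infty$ is rational. A class in $H^{1}(X_{1}(N)(\C),\C)$ is called \emph{algebraic} if it lies in $H^{1}_{\dR}(X_{1}(N)/\Qb)$. For a cusp form $f$ of weight $2$, put $\omega_{f}:=2\pi if(\tau)d\tau$, and let $f^{*}$ be the form with complex conjugate coefficients. If $F$ is on $\Gamma_{1}(N)$, then $dF^{+}$ is a differential of the second kind and $dF=dF^{+}-\frac{1}{4\pi}\overline{\omega_{\xi_{0}(F)}}$. Thus
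\begin{align}\label{class}
[dF^{+}]=\frac{1}{4\pi}\,[\overline{\omega_{\xi_{0}(F)}}].
\end{align}
For a newform $g$ of level $M$, let $H_{g}\subset H^{1}(X_{1}(M)(\C),\C)$ be the space on which $T_{n}=a_{g}(n)$ for all $n$ prime to $M$. It has the basis $[\omega_{g}],[\overline{\omega_{g^{*}}}]$. The projection onto $H_{g}$ is a $\Qb$-linear combination of Hecke operators, so it preserves algebraic classes and Hodge types.

\begin{proposition}\label{dictionary}
Let $F$ be a harmonic Maass form of weight $0$ on $\Gamma_{1}(N)$.

\textup{(1)} Write $\xi_{0}(F)=\sum c_{g,d}\,g(d\tau)$ in the basis given by newform theory. If $F^{+}$ has algebraic coefficients, then every class $\overline{c_{g,d}}\,[\overline{\omega_{g}}]$ is algebraic.

\textup{(2)} If $F$ is good for $g$, then there is $\alpha\in\C$ such that the class $[dF^{+}]-\alpha[\omega_{g^{*}}]$ is algebraic and $na^{+}(n)-\alpha\,\overline{a_{g}(n)}\in\Qb$ for all $n\geq1$.
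\end{proposition}

\begin{proof}
(1) By the $q$-expansion principle, $dF^{+}$ is defined over $\Qb$. The degeneracy maps give an isomorphism $\bigoplus_{g,d}H_{g}\to H^{1}(X_{1}(N)(\C),\C)$ which identifies the algebraic classes on both sides. Now apply \eqref{class}.

(2) The polar parts of $dF^{+}$ are defined over $\Qb$ and have no residues. By Riemann--Roch, some differential $\eta$ over $\Qb$ has the same polar parts. The class $[dF^{+}]$ lies in $H_{g^{*}}$ by \eqref{class}, and $dF^{+}-\eta$ is holomorphic. Projecting onto $H_{g^{*}}$, we find $\alpha$ such that $[dF^{+}]-\alpha[\omega_{g^{*}}]$ is algebraic. The holomorphic differential $dF^{+}-\alpha\omega_{g^{*}}-\eta$ then has an algebraic class, so it is defined over $\Qb$. Its $q$-expansion gives the claim.
\end{proof}

\section{Hecke orbits associated to a Hodge structure of K3 type}\label{sec orbit}
Here we realize a de Rham class as a point of a flat bundle over a Shimura variety and study its Hecke translates. We rely on Deligne's theorem that Hodge classes on abelian varieties are absolute Hodge \cite[Proposition 2.9 and Theorem 2.11]{De2}. In particular, a Hodge class on an abelian variety over $\Qb$ is defined over $\Qb$ in de Rham cohomology, and it is fixed by an open subgroup of the Galois group in \'etale cohomology.

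\begin{dfn}\label{K3}
Let $E\subset\R$ be a totally real number field. An \emph{$E$-structure of K3 type over $\Qb$} consists of a Hodge substructure $V\subset\End H^{1}(A(\C),\Q)$ for an abelian variety $A/\Qb$, an action of $E$ on $V$ by Hodge endomorphisms, and a symmetric $E$-bilinear form $(\ ,\ )\colon V\times V\to E$ which is a morphism of Hodge structures. For every $\iota\colon E\to\R$, we require that the $(1,-1)$-part of $V\otimes_{E,\iota}\C$ is a line, that the form is negative definite on the real points of the sum of the $(1,-1)$- and $(-1,1)$-parts, and that it is positive definite on the real points of the $(0,0)$-part.
\end{dfn}

We write $V_{\C}:=V\otimes_{E}\C$, using the given embedding of $E$. This is a direct summand of $V\otimes_{\Q}\C$, and
\begin{align*}
V_{\dR}:=V_{\C}\cap\End H^{1}_{\dR}(A/\Qb)
\end{align*}
is a $\Qb$-structure on it. For a prime $\fl$ of $E$, an open subgroup of $\Gal(\Qb/\Q)$ acts on $V_{\fl}:=V\otimes_{E}E_{\fl}$ by $E_{\fl}$-linear isometries. We shall derive Theorem \ref{main3} from its homogeneous version.

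\begin{thm}\label{homog}
Let $V$ be an $E$-structure of K3 type over $\Qb$ and let $\gamma\in V$ satisfy $(\gamma,\gamma)\neq0$. Assume that, for some prime $\fl$, the orbit of $\gamma$ under every sufficiently small open subgroup of $\Gal(\Qb/\Q)$ spans $V_{\fl}$. Then $(\lambda,\gamma)\neq0$ for every nonzero $\lambda\in V_{\dR}$.
\end{thm}

From here to the end of Section \ref{sec aux}, we fix such $V,\gamma,\fl$ and assume that
\begin{align}\label{relation}
0\neq\lambda\in V_{\dR},\qquad(\lambda,\gamma)=0.
\end{align}
Let $\ell$ be the rational prime below $\fl$. Put $m:=\dim_{E}V\geq2$, let $L:=E^{2m+6}$ with the sum of squares and Hodge type $(0,0)$, and set
\begin{align*}
\Lambda:=V\oplus L,\qquad G:=\Spin(\Lambda),\qquad H:=\Spin(E\gamma\oplus L).
\end{align*}
We write $G_{\infty}:=G(E\otimes\R)$ and $G_{\fl}:=G(E_{\fl})$, and similarly for $H$. The connected group $G_{\infty}$ acts on $\Lambda_{\C}:=\Lambda\otimes_{E}\C$. By \eqref{relation},
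\begin{align}\label{fix}
H_{\infty}\text{ fixes }\lambda.
\end{align}
The $G_{\infty}$-orbit of the given Hodge structure $x_{0}$ on $\Lambda$ is a Hermitian symmetric domain $\D$, which we realize as a bounded domain in $\C^{s}$.

We recall the Kuga--Satake construction (cf. \cite{De1}). Let $\Cl$ be the Clifford algebra of $\Lambda$ over $E$, regarded as a $\Q$-vector space. Both $G$ and $\Lambda$ act on it by left multiplication. Each $x\in\D$ gives a complex structure on $\Cl\otimes\R$ for which $\Lambda\subset\End(\Cl)$ is a Hodge substructure. These complex structures are polarized by $\operatorname{Tr}_{\Cl/\Q}(v\delta w^{*})$. Here $*$ is the main involution, and $\delta$ is a product of two orthogonal totally negative vectors and an element of $E$ with suitable signs. We obtain a Shimura datum of Hodge type for the subgroup of $\operatorname{Res}_{E/\Q}\operatorname{GSpin}(\Lambda)$ with rational spinor norm.

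Fix an $\mathcal{O}_{E}$-lattice $\Cl_{\Z}$ on which the polarization is integral, and take its stabilizer as the level at $\ell$. By \cite[Lemma 2.1.2]{Ki}, for a suitable neat level away from $\ell$, the Shimura variety is a closed subvariety of a moduli variety $\mathcal{A}$ of polarized abelian varieties with level structure prime to $\ell$. Let $K\subset G_{\fl}$ be the stabilizer of the lattice, and let $\Gamma\subset G(E)$ be the subgroup defined by the level conditions away from $\fl$. Then $\Gamma$ is a lattice in $G_{\infty}\times G_{\fl}$, and $\Gamma_{H}:=\Gamma\cap H(E)$ is a lattice in $H_{\infty}\times H_{\fl}$. The Witt index of $L_{\fl}$ is at least $m+1$, so $G_{\fl}$ and $H_{\fl}$ have rank at least $2$. Strong approximation \cite[Theorem 7.12]{PR} shows that $G_{\fl}=\Gamma K$, that $\Gamma$ is dense in $G_{\infty}$, and that $\Gamma_{H}$ is dense in $H_{\infty}$. Put
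\begin{align*}
S:=\Gamma\backslash(\D\times G_{\fl}/K),\qquad Y:=\Gamma\backslash(\D\times\Lambda_{\C}\times G_{\fl}/K).
\end{align*}
Then $S$ is a connected component of the Shimura variety, and $[x,b]$ is the abelian variety with complex structure $x$ and lattice $b\,\Cl_{\Z}$. The space $Y$ is a flat subbundle of $\End(\mathcal{H})|_{S}$, where $\mathcal{H}$ is the de Rham homology of the universal abelian scheme. It is cut out by a $\Qb$-linear combination of Hodge classes, so $Y$ and its connection are defined over $\Qb$. The \emph{leaves} of $Y$ are the horizontal maps $x\mapsto[x,v,b]$ with $v,b$ fixed. We define
\begin{align*}
\Phi\colon\Gamma\backslash(G_{\infty}\times G_{\fl})\to Y,\quad\Phi(g,b):=[gx_{0},g\lambda,b],\qquad y(b):=[x_{0},\lambda,b].
\end{align*}

\begin{lem}\label{galois}
All points $y(b)$ are algebraic. There are a number field $k$, over which $S$, $Y$ and the connection are defined, and a continuous homomorphism
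\begin{align*}
\Gal(\Qb/k)\to K\cap\Spin(V_{\fl}),\qquad\sigma\mapsto r_{\sigma},
\end{align*}
which lifts the Galois action on $V_{\fl}$ and satisfies $\sigma y(b)=y(r_{\sigma}b)$ for all $b\in G_{\fl}$.
\end{lem}

\begin{proof}
Let $B$ be the abelian variety $[x_{0},1]$. The inclusion $V\to\End H_{1}(B,\Q)$ is given by a Hodge class on a power of $A_{\C}\times B$, which is absolute Hodge. For $\sigma\in\operatorname{Aut}(\C/\Qb)$ we have $\sigma A=A$, so the Hodge structure on $\Lambda$ at $\sigma[x_{0},1]$ is isomorphic to $V\oplus L$. Only countably many points of $S$ have this property. Hence $[x_{0},1]$ is algebraic. Deligne's theorem now shows that $\lambda$ is an endomorphism of the de Rham homology of $B$ defined over $\Qb$. The point $y(b)$ is obtained from $(B,\lambda)$ by a quasi-isogeny, so it is algebraic.

Choose $k$ such that $S$, $Y$, the connection, $y(1)$, the endomorphisms of $B$ given by $E$ and $L$, and the above inclusion of $V$ are defined over $k$. Since $\Spin\to\operatorname{SO}$ is a local isomorphism, the lift $r_{\sigma}$ exists after enlarging $k$. Let $\rho$ be the Galois action on $T_{\ell}B=\Cl_{\Z}\otimes\Z_{\ell}$. Conjugation by $\rho(\sigma)$ and conjugation by $r_{\sigma}$ agree on $\Lambda_{\fl}$, and hence on the Clifford algebra it generates. The point $\sigma y(b)$ is obtained from $(B,\lambda)$ by passing to the lattice
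\begin{align*}
\rho(\sigma)b\,T_{\ell}B=\rho(\sigma)b\rho(\sigma)^{-1}T_{\ell}B=r_{\sigma}br_{\sigma}^{-1}T_{\ell}B=r_{\sigma}b\,T_{\ell}B.
\end{align*}
This proves the formula.
\end{proof}

We denote by $h$ the absolute logarithmic Weil height with respect to fixed projective embeddings. A morphism of quasi-projective varieties over $\Qb$ satisfies $h(f(x))\ll h(x)+1$, and the reverse inequality also holds if $f$ is finite.

\begin{lem}\label{height}
Let $\mathcal{B}\subset G_{\fl}$ be compact. As $b$ runs over the products of $j\geq1$ elements of $\mathcal{B}$, there are at most $e^{O(j)}$ points $y(b)$. Each has degree at most $e^{O(j)}$ and height $O(j^{2})$.
\end{lem}

\begin{proof}
The first two bounds follow from the finiteness of $K\mathcal{B}K/K$ and Lemma \ref{galois}. Write $b=b_{1}\cdots b_{j}$, put $y_{\nu}:=y(b_{1}\cdots b_{\nu})$, and let $B_{\nu}\in\mathcal{A}(\Qb)$ be its image. There is an isogeny $B\to B_{\nu}$ of degree $e^{O(\nu)}$. By \cite{Fa}, an isogeny of degree $n$ raises the stable Faltings height by at most $\frac12\log n$, and $h$ is bounded on $\mathcal{A}$ by an affine function of that height. Hence $h(B_{\nu})\ll\nu+1$.

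The quasi-isogeny $\varphi\colon B_{\nu}\to B_{\nu+1}$ respects polarizations and level structures, and $\ell^{c}\varphi^{\pm1}$ are isogenies for a fixed $c$. Such quasi-isogenies are parametrized by a variety finite over $\mathcal{A}$, on which they give an algebraic isomorphism between the two pull-backs of $\End(\mathcal{H})$. Trivialize $\End(\mathcal{H})$ on a finite open cover of $\mathcal{A}$, and choose a member of the cover for each $B_{\nu}$. The matrix carrying the fibre coordinates of $y_{\nu}$ to those of $y_{\nu+1}$ then has height $O(\nu+1)$. Summing over $\nu<j$ gives $h(y_{j})\ll j^{2}$.
\end{proof}

The Hodge line bundle on $S$, the tangent bundle and $Y$ carry metrics that come from $G_{\infty}$-invariant metrics on $\D$. For a point $x$ of a closed subvariety of affine space, let $|x|$ be $2$ plus the maximum of the absolute values of its coordinates. By \cite[Theorem 3.1]{Mu} (see also \cite{Ha}), these bundles extend to a toroidal compactification in such a way that the metrics and their duals grow at most logarithmically. Consequently, if $\phi$ is an algebraic section of a tensor product of these bundles and their duals on an affine open subset of $S$, then
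\begin{align}\label{growth}
\|\phi(x)\|\leq|x|^{O(1)}.
\end{align}

\begin{lem}\label{sections}
There are a power $\mathcal{L}$ of the Hodge line bundle and sections $X_{0},\dots,X_{s+1}$ over $\Qb$ of its pull-back to $Y$ with the following properties.

\textup{(1)} For every compact $\Omega\subset\D$, the norms $\|X_{i}([x,\lambda,b])\|$ are bounded for $x\in\Omega$ and $b\in G_{\fl}$.

\textup{(2)} No nonzero homogeneous polynomial in $X_{0},\dots,X_{s+1}$ vanishes on the image of $\Phi$.
\end{lem}

\begin{proof}
The Hodge bundle is ample on the minimal compactification of $\mathcal{A}$. So there is a Siegel cusp form $f$ over $\Qb$ which is nonzero at $[x_{0},1]$, and $S_{f}:=S\cap\{f\neq0\}$ is affine. Its coordinate ring is generated by quotients of cusp forms by powers of $f$. Cusp forms have bounded norm, so $|x|\ll\|f(x)\|^{-c}$ on $S_{f}$ for some $c$.

Choose algebraically independent regular functions $\phi_{1},\dots,\phi_{s}$ on $S_{f}$. The stabilizer $K_{\infty}$ of $x_{0}$ in $G_{\infty}$ is connected and fixes no nonzero vector of $\Lambda_{\C}$. We can therefore choose a section $\phi_{s+1}$ of the dual of $Y$ on $S_{f}$ which is not constant on $\Phi(K_{\infty}\times\{1\})$. All these choices can be made over $\Qb$. Put $X_{0}:=f^{a}$ and $X_{i}:=f^{a}\phi_{i}$. For large $a$ these extend over $S$, and (1) follows from \eqref{growth}.

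For $g$ near $1$, the functions $\phi_{1},\dots,\phi_{s}$ are constant on $\Phi(gK_{\infty}\times\{1\})$, while $\phi_{s+1}$ takes infinitely many values there. If a polynomial in the $\phi_{i}$ vanishes on the image of $\Phi$, its coefficients with respect to $\phi_{s+1}$ must vanish on a nonempty open subset of $S(\C)$. They are then zero, which proves (2).
\end{proof}

Finally, we cover $S$ by finitely many affine open sets, called \emph{charts}. On each chart we fix \'etale coordinates $z_{1},\dots,z_{s}$, a generator $\varepsilon$ of $\mathcal{L}$, a trivialization of $Y$, and a closed embedding into affine space. Thus $|y|$ is defined for $y\in Y$ above a chart. We enlarge $k$ so that these data and the $X_{i}$ are defined over $k$.

\section{Equidistribution of Hecke translates}\label{sec equi}
We now choose a sequence of finite sets of Hecke translates and describe their distribution. The input is the decay of matrix coefficients.

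\begin{thm}[\cite{HM}, {\cite[Theorem 1.1]{Oh}}]\label{decay}
Let $\mathcal{G}$ be the group of points of a simply connected almost simple linear algebraic group of rank at least $2$ over $E_{\fl}$. In a unitary representation of $\mathcal{G}$ without nonzero invariant vectors, all matrix coefficients tend to $0$ at infinity. Moreover, there is $\delta_{0}>0$ such that
\begin{align*}
|\langle gv,v\rangle|\ll_{K'}\|g\|^{-\delta_{0}}\|v\|^{2}
\end{align*}
for every vector $v$ fixed by a given compact open subgroup $K'$.
\end{thm}

Since $\Gamma$ is dense in $G_{\infty}$, this applies to $G_{\fl}$ acting on the functions of mean zero in $L^{2}(\Gamma\backslash(G_{\infty}\times G_{\fl}))$. It applies in the same way to $H_{\fl}$ and
\begin{align*}
\mathcal{X}:=\Gamma_{H}\backslash(H_{\infty}\times H_{\fl}).
\end{align*}
On both quotients, $\vol$ denotes the invariant probability measure.

By the hypothesis of Theorem \ref{homog}, there are $\sigma_{1},\dots,\sigma_{m}\in\Gal(\Qb/k)$ such that the vectors $\gamma_{i}:=r_{i}\gamma$, with $r_{i}:=r_{\sigma_{i}}$, form a basis of $V_{\fl}$. Choose $e_{i}',f_{i}\in L_{\fl}$ for $1\leq i\leq m$ with $(e_{i}',e_{j}')=(f_{i},f_{j})=0$ and $(e_{i}',f_{j})=\delta_{ij}$, and a non-isotropic vector $f_{0}\in L_{\fl}$ orthogonal to all of them. Put
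\begin{align*}
e_{i}:=\gamma_{i}+e_{i}'-\frac12\sum_{j=1}^{m}(\gamma_{i},\gamma_{j})f_{j}.
\end{align*}
Then $(e_{i},e_{j})=0$ and $(e_{i},f_{j})=\delta_{ij}$, so the planes $\langle e_{i},f_{i}\rangle$ are hyperbolic and mutually orthogonal. Let $\varpi$ be a uniformizer of $E_{\fl}$, and take $t_{i}\in\Spin\langle e_{i},f_{i}\rangle$ with $t_{i}e_{i}=\varpi^{-2}e_{i}$ and $t_{i}f_{i}=\varpi^{2}f_{i}$. The $t_{i}$ commute. Since $e_{i},f_{i}\in E_{\fl}\gamma_{i}\oplus L_{\fl}$, we have
\begin{align}\label{inH}
r_{i}^{-1}t_{i}r_{i}\in H_{\fl}.
\end{align}
We read the indices of $\sigma_{i},r_{i},e_{i},t_{i}$ modulo $m$ and put $a_{j}:=t_{1}t_{2}\cdots t_{j}$. Let $Q\subset G_{\fl}$ be the stabilizer of the isotropic subspace $I:=\langle e_{1},\dots,e_{m}\rangle$, and let $U:=K\cap\Spin(L_{\fl})$. Note that $U$ commutes with every $r_{\sigma}$.

\begin{lem}\label{wave}
There is a compact open subgroup $Q_{0}\subset Q$ such that $a_{j}^{-1}Q_{0}a_{j}\subset K$ for all $j\geq0$. Moreover, $\Lie U+\Lie Q=\Lie G_{\fl}$.
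\end{lem}

\begin{proof}
The operator $\operatorname{Ad}(a_{m}^{-1})$ is diagonalizable on $\Lie Q$, with eigenvalues $1,\varpi^{2},\varpi^{4}$. Each $a_{j}$ is a nonnegative power of $a_{m}$ times one of $a_{0},\dots,a_{m-1}$. Hence the $\operatorname{Ad}(a_{j}^{-1})$ are uniformly bounded on $\Lie Q$, and the exponential map gives $Q_{0}$.

The isotropic $m$-planes which project isomorphically onto $V$ form an open subset of the variety of all isotropic $m$-planes, and this subset contains $I$. They are the graphs of the linear maps $V\to L$ that multiply the form by $-1$. By Witt's theorem, $\Spin(L)$ acts transitively on them over an algebraic closure. So its orbit through $I$ is open, which is the second claim.
\end{proof}

Let $\mu$ be the Haar probability measure on $U$. Let $\mu_{j}$ be its image under $u\mapsto y(ua_{j})$, and let $\Sigma_{j}\subset Y(\Qb)$ be the finite support of $\mu_{j}$. By Lemma \ref{wave}, $UQ_{0}$ is open in $G_{\fl}$. We fix a finite extension $k'/k$ such that $r_{\sigma}\in UQ_{0}$ for all $\sigma\in\Gal(\Qb/k')$.

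\begin{lem}\label{invariant}
Every $\mu_{j}$ is invariant under $\Gal(\Qb/k')$.
\end{lem}

\begin{proof}
Write $r_{\sigma}=u_{\sigma}w$ with $u_{\sigma}\in U$ and $w\in Q_{0}$. Lemmas \ref{galois} and \ref{wave} give $\sigma y(ua_{j})=y(ur_{\sigma}a_{j})=y(uu_{\sigma}a_{j})$.
\end{proof}

\begin{proposition}\label{dense}
If a Zariski closed subset $Z\subset Y$ does not contain the image of $\Phi$, then $\mu_{j}(Z)\to0$ as $j\to\infty$.
\end{proposition}

\begin{proof}
The set $\mathcal{N}:=\Phi^{-1}(Z)$ is closed and right $K$-invariant. Since $G_{\fl}=\Gamma K$, it comes from a proper real analytic subset of the connected group $G_{\infty}$, so $\vol(\mathcal{N})=0$. Let $\mathcal{W}$ be a compact neighbourhood of $1$ in $G_{\infty}$. If $y(ua_{j})\in Z$, then $(g,uwa_{j})\in\mathcal{N}\mathcal{W}$ for all $g\in\mathcal{W}$ and $w\in Q_{0}$. For independent Haar distributed $u\in U$ and $w\in Q_{0}$, the product $uw$ is uniformly distributed on the open set $UQ_{0}$. Therefore $\mu_{j}(Z)$ is at most the proportion of $\mathcal{W}\times UQ_{0}$ that is carried into $\mathcal{N}\mathcal{W}$ by right translation by $a_{j}$. Since $a_{j}\to\infty$, this proportion tends to $\vol(\mathcal{N}\mathcal{W})$ by Theorem \ref{decay}. Finally, $\vol(\mathcal{N}\mathcal{W})\to0$ as $\mathcal{W}$ shrinks to $\{1\}$.
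\end{proof}

The next proposition compares two consecutive levels. For a given $j$, we put
\begin{align}\label{step}
r:=r_{j+1},\qquad b:=r^{-1}a_{j},\qquad t:=r^{-1}t_{j+1}r,\qquad K_{j}:=H_{\fl}\cap bKb^{-1}.
\end{align}
Then $t\in H_{\fl}$ by \eqref{inH}, and $tb=r^{-1}a_{j+1}$. For $u\in U$, Lemma \ref{galois} gives
\begin{align}\label{conj}
y(ub)=\sigma_{j+1}^{-1}y(ua_{j}),\qquad y(utb)=\sigma_{j+1}^{-1}y(ua_{j+1}).
\end{align}
Let $d:=\dim H_{\infty}$, and let $\mathcal{W}_{\eta}\subset H_{\infty}$ be the exponential of the ball of radius $\eta$ for a fixed norm on $\Lie H_{\infty}$.

\begin{proposition}\label{equi}
There is $\delta>0$ with the following property. Let $j\geq1$, let $\eta>0$ be small, let $t'\in\{1,t\}$, and let $\mathcal{Y}\subset\mathcal{X}$ be measurable and right $K_{j}$-invariant. Then the proportion of $(g,u)\in\mathcal{W}_{\eta}\times U$ with $(g,ut')\in\mathcal{Y}$ is
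\begin{align*}
\vol(\mathcal{Y})+O(\eta^{-d}e^{-\delta j}).
\end{align*}
\end{proposition}

\begin{proof}
Put $Q_{1}:=H_{\fl}\cap r^{-1}Q_{0}r$. Since $t'b$ is $r^{-1}a_{j}$ or $r^{-1}a_{j+1}$, Lemma \ref{wave} shows that $t'^{-1}Q_{1}t'\subset K_{j}$. Hence the proportion does not change if we replace $ut'$ by $uwt'$, with $w$ Haar distributed in $Q_{1}$. The element $r$ centralizes $U$, and $U\subset H_{\fl}$, so the same lemma gives $\Lie U+\Lie Q_{1}=\Lie H_{\fl}$. Thus $uwt'$ is uniformly distributed on the compact open set $UQ_{1}t'\subset H_{\fl}$.

The proportion is therefore $\int_{\mathcal{Y}}\varphi$, where $\varphi$ is the density of the image in $\mathcal{X}$ of the uniform probability measure on $\mathcal{W}_{\eta}\times UQ_{1}t'$. At most $2m$ sets $UQ_{1}t'$ occur as $j$ varies, and $\Gamma_{H}$ is discrete. So $\varphi\ll\eta^{-d}$, and $\varphi$ is fixed by an open subgroup of $H_{\fl}$ independent of $j$ and $\eta$.

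Identify $\Lie G_{\fl}$ with $\bigwedge^{2}\Lambda_{\fl}$, and consider the unipotent one-parameter subgroup
\begin{align*}
n(z):=r^{-1}\exp(z\,e_{j+1}\wedge f_{0})\,r\in H_{\fl}\qquad(z\in E_{\fl}).
\end{align*}
We have $b^{-1}n(z)b=\exp(\varpi^{2\lfloor j/m\rfloor}z\,e_{j+1}\wedge f_{0})$. Hence $K_{j}$ contains the compact group $J:=\{n(z):|z|\leq R\}$ for some $R\gg|\varpi|^{-2j/m}$. Let $\mathbb{E}_{J}$ be the orthogonal projection onto the $J$-invariant functions. Since $\mathcal{Y}$ is $J$-invariant,
\begin{align*}
\Big|\int_{\mathcal{Y}}(\varphi-1)\Big|^{2}\leq\|\mathbb{E}_{J}(\varphi-1)\|^{2}=\int_{J}\langle n(\varphi-1),\varphi-1\rangle\,dn,
\end{align*}
where $dn$ has total mass $1$. We have $\|n(z)\|\gg\max(1,|z|)$, and we may assume that $\delta_{0}<1$. By Theorem \ref{decay}, the right-hand side is $O(\eta^{-2d}R^{-\delta_{0}})$.
\end{proof}

\section{The auxiliary section and its zeros}\label{sec aux}
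This section contains the proof of Theorem \ref{homog}. We begin with a Schwarz lemma for zeros on the real torus $\T:=(\R/2\pi\Z)^{d}$.

\begin{lem}\label{schwarz}
For $\rho>0$ there is $c>0$ with the following property. Let $f$ be holomorphic near the tube $\{\theta\in(\C/2\pi\Z)^{d}:|\operatorname{Im}\theta_{\nu}|\leq2\rho\text{ for all }\nu\}$, with $|f|\leq1$ on this tube. Let $0<\eta<c$. Suppose that $f$ vanishes to order at least $M$ on a subset of $\T$ whose $\eta$-neighbourhood in $\T$ has measure at least $\beta$. Then
\begin{align*}
\log|f(0)|\leq-cM\beta/\eta.
\end{align*}
\end{lem}

\begin{proof}
We may assume that $f\neq0$. The function $v(y):=\int_{\T}\log|f(x+iy)|\,dx$ is finite, convex and nonpositive on $[-2\rho,2\rho]^{d}$. Put $A:=-v(0)$. Convexity gives $v(y)\geq2v(0)-v(-y)\geq-2A$. Hence $v$ has Lipschitz constant $O(A)$ on $[-\rho,\rho]^{d}$. Integrating by parts against a cutoff function, we see that the positive measure $\Delta v$ has mass $O(A\eta^{d-1})$ on the ball $|y|\leq\eta$.

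Among the given zeros we can find $\gg\beta\eta^{-d}$ points at mutual distance at least $2\eta$. By Lelong's inequality, $\Delta\log|f|$ has mass $\gg M\eta^{2d-2}$ on the complex ball of radius $\eta$ around each of them. These balls are disjoint, and $\Delta v$ is the image of $\Delta\log|f|$ under $\theta\mapsto\operatorname{Im}\theta$. So $M\beta\eta^{d-2}\ll A\eta^{d-1}$, that is, $A\gg M\beta/\eta$.

Now apply the Poisson inequality on the annulus $|\operatorname{Im}\theta_{\nu}|\leq\rho$ in each variable in turn. Since $\log|f|\leq0$, we obtain $\log|f(0)|\leq c'v(\rho,\dots,\rho)$ for some $c'>0$. By convexity, $v(\rho,\dots,\rho)\leq-A/2$.
\end{proof}

To use this lemma on $\D$, we parametrize a neighbourhood of $1$ in $H_{\infty}$ by $\T$. The elements $\zeta\in\Lie H_{\infty}$ with $\exp(2\pi\zeta)=1$ span an ideal. This ideal contains infinitesimal rotations of $L$ in every simple factor, so it is all of $\Lie H_{\infty}$. Choose a basis $\zeta_{1},\dots,\zeta_{d}$ of such elements and put
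\begin{align*}
\kappa\colon\T\to H_{\infty},\qquad\kappa(\theta):=\exp(\theta_{1}\zeta_{1})\cdots\exp(\theta_{d}\zeta_{d}).
\end{align*}
Fix a closed ball $\T_{0}\subset\T$ around $0$ such that $\kappa$ is a diffeomorphism from a neighbourhood of $\T_{0}$ onto its image. The domain $\D$ is open in its compact dual. Hence, for some $\rho>0$, the map $\theta\mapsto\kappa(\theta)x_{0}$ extends holomorphically to a neighbourhood of the tube in Lemma \ref{schwarz} and sends that tube into a compact set $\Omega\subset\D$.

A homogeneous polynomial $P\in\Z[X_{0},\dots,X_{s+1}]$ of degree $T\geq2$ defines a section of $\mathcal{L}^{T}$ on $Y$, also denoted by $P$. Let $\ord_{y}P$ be the order of vanishing at $y$ of its restriction to the leaf through $y$. Above a chart, let $\partial_{\nu}$ be the horizontal lift of $\partial/\partial z_{\nu}$. These are commuting algebraic vector fields defined over $k$, and $\ord_{y}P$ is the least $|\alpha|$ for which
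\begin{align*}
D_{\alpha}P(y):=\frac{1}{\alpha!}\,\partial^{\alpha}(\varepsilon^{-T}P)(y)
\end{align*}
is nonzero. In particular, $\ord_{y}P$ is invariant under $\Gal(\Qb/k)$.

Express the functions $X_{i}/\varepsilon$, and the $\partial_{\nu}$-derivatives of the affine coordinates, as polynomials over $k$ in those coordinates. If $P$ is a monomial and $|\alpha|\leq2T$, Leibniz's rule writes $D_{\alpha}P$ as a polynomial of degree $O(T)$ whose coefficients have size $T^{O(T)}$. These coefficients have a common denominator of size $T^{O(T)}$ which does not depend on the monomial. Hence the vector of the numbers $D_{\alpha}P(y)$, with $P$ running over the monomials, has height $O(T(h(y)+\log T))$. For a general $P\neq0$ with largest coefficient $|P|$, it follows that
\begin{align}\label{size}
h(D_{\alpha}P(y))\leq\log|P|+O(T(h(y)+\log T)).
\end{align}
In what follows, $j_{0}$ is a large integer, and no implied constant depends on $j_{0}$ or $j$.

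\begin{lem}\label{siegel}
There is a nonzero homogeneous $P\in\Z[X_{0},\dots,X_{s+1}]$ of degree $T$, with $\log T\ll j_{0}$ and $\log|P|\ll Tj_{0}^{2}$, such that $\ord_{y}P\geq2T$ for all $y\in\Sigma_{j_{0}}$.
\end{lem}

\begin{proof}
There are at least $T^{s+1}/(s+1)!$ unknown coefficients. Each point imposes at most $(2T)^{s}$ linear equations. By Lemma \ref{height}, the sum of the degrees of the fields of definition of all these equations is at most $e^{O(j_{0})}T^{s}$, and their heights are $O(T(j_{0}^{2}+\log T))$. Take $T=c^{j_{0}}$ for a sufficiently large fixed integer $c$. The number of unknowns is then more than twice that sum, and Siegel's lemma (cf. \cite[Section 2.9]{BG}) gives $P$.
\end{proof}

We fix this $P$. For $j\geq j_{0}$, put
\begin{align*}
T_{j}:=2T-T\sum_{j_{0}\leq i<j}i^{-2}\geq T,\qquad Z_{j}:=\{y\in\Sigma_{j}:\ord_{y}P\geq T_{j}\}.
\end{align*}

\begin{proposition}\label{extrapolation}
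If $j_{0}$ is large enough, then $\mu_{j+1}(Z_{j+1})\geq\mu_{j}(Z_{j})-4j^{-2}$ for all $j\geq j_{0}$.
\end{proposition}

\begin{proof}
We use the notation \eqref{step} and take $\eta:=j^{-9}$. For large $j_{0}$, the error term in Proposition \ref{equi} is at most $j^{-2}$.

\emph{Step 1: new points whose leaves contain many old zeros.}
Let $U':=\{u\in U:y(ua_{j})\in Z_{j}\}$, and let $\mathcal{Z}$ be the image of $\mathcal{W}_{\eta}\times U'K_{j}$ in $\mathcal{X}$. Proposition \ref{equi} with $t'=1$ gives $\vol(\mathcal{Z})\geq\mu_{j}(Z_{j})-j^{-2}$. Let $\mathcal{Y}$ be the set of $z\in\mathcal{X}$ such that $z\kappa(\theta)\in\mathcal{Z}$ for a proportion at least $j^{-2}$ of the $\theta\in\T_{0}$. It is right $K_{j}$-invariant. The average of this proportion over $\mathcal{X}$ is $\vol(\mathcal{Z})$, so $\vol(\mathcal{Y})\geq\vol(\mathcal{Z})-j^{-2}$. Put
\begin{align*}
U'':=\{u\in U:(g,ut)\in\mathcal{Y}\text{ for some }g\in\mathcal{W}_{\eta}\}.
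\end{align*}
Proposition \ref{equi} with $t'=t$ gives
\begin{align}\label{measure}
\mu(U'')\geq\mu_{j}(Z_{j})-3j^{-2}.
\end{align}

\emph{Step 2: the analytic upper bound.}
Fix $u\in U''$ and a corresponding $g$. The pull-back of the metrized bundle $\mathcal{L}$ by $x\mapsto[x,utb]$ is a homogeneous bundle on $\D$ which does not depend on $u$ or $j$. We use one fixed holomorphic trivialization of it to regard
\begin{align*}
p(x):=P([x,\lambda,utb])
\end{align*}
as a function on $\D\subset\C^{s}$. Put $p_{\alpha}:=\frac{1}{\alpha!}(\partial/\partial x)^{\alpha}p$. By Lemma \ref{sections} (1), Lemma \ref{siegel} and Cauchy's inequalities, $\log|p_{\alpha}|\leq O(Tj^{2})$ on $\Omega$ for $|\alpha|\leq2T$.

Let $\theta\in\T_{0}$ satisfy $(g\kappa(\theta),ut)\in\mathcal{Z}$. Then $(g\kappa(\theta),ut)=\psi\cdot(g',u'w)$ with $\psi\in\Gamma_{H}$, $g'\in\mathcal{W}_{\eta}$, $u'\in U'$ and $w\in K_{j}$. We can write $g\kappa(\theta)g'^{-1}=\kappa(\theta')$ with $|\theta'-\theta|\ll\eta$. By \eqref{fix} we have $\psi\lambda=\lambda$, and therefore
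\begin{align*}
[\kappa(\theta')x_{0},\lambda,utb]=[\psi x_{0},\psi\lambda,\psi u'wb]=y(u'b).
\end{align*}
By \eqref{conj}, $p$ vanishes to order at least $T_{j}$ at $\kappa(\theta')x_{0}$.

Let $|\alpha|<T_{j+1}$. We have shown that $\theta\mapsto p_{\alpha}(\kappa(\theta)x_{0})$ vanishes to order at least $Tj^{-2}$ on a subset of $\T$ whose $O(\eta)$-neighbourhood has measure $\gg j^{-2}$. Lemma \ref{schwarz} gives constants $c_{1},c_{2}>0$ such that, for large $j_{0}$,
\begin{align}\label{small}
\log|p_{\alpha}(x_{0})|\leq O(Tj^{2})-c_{1}Tj^{-2}\cdot j^{-2}\cdot j^{9}\leq-c_{2}Tj^{5}.
\end{align}

\emph{Step 3: Liouville's inequality.}
Call a point of $\Sigma_{j+1}$ \emph{marked} if it equals $y(ua_{j+1})$ for some $u\in U''$. By Lemma \ref{invariant}, $\mu_{j+1}$ is uniform on each $\Gal(\Qb/k')$-orbit. Discard the orbits in which the proportion of marked points is less than $j^{-2}$. The marked points discarded in this way have total measure at most $j^{-2}$. By \eqref{measure}, the remaining orbits have measure at least $\mu_{j}(Z_{j})-4j^{-2}$. It is enough to show that they lie in $Z_{j+1}$.

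Let $y$ belong to a remaining orbit, and suppose that $\nu:=\ord_{y}P<T_{j+1}$. Choose a chart below $y$ and a multi-index $\alpha$ with $|\alpha|=\nu$ and $\beta:=D_{\alpha}P(y)\neq0$. Then $\beta\in k(y)$, and $h(\beta)\ll Tj^{2}$ by \eqref{size} and Lemmas \ref{height} and \ref{siegel}.

By \eqref{conj}, each marked point of the orbit gives a conjugate $y'=y(utb)$ of $y$ over $k$, with $u\in U''$. The number of these conjugates is $\gg j^{-2}[k(y):\Q]$. The corresponding function $p$ has order exactly $\nu$ at $x_{0}$. So the conjugate $\beta'=D_{\alpha}P(y')$ is obtained from the homogeneous part of degree $\nu$ of $p$ by making the linear substitution $\partial x/\partial z$, multiplying by $\varepsilon(x_{0})^{-T}$, and taking one coefficient. By \eqref{growth}, applied to $\partial/\partial z_{i}$ and to $\varepsilon^{-1}$, both $|\varepsilon(x_{0})|^{-1}$ and the entries of this substitution are at most $|y'|^{O(1)}$. Thus \eqref{small} gives
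\begin{align*}
\log|\beta'|\leq-c_{2}Tj^{5}+O(T\log|y'|).
\end{align*}
The sum of $\log|y'|$ over all conjugates is $O([k(y):\Q](h(y)+1))$. Summing over the conjugates found above, we obtain
\begin{align*}
-h(\beta)\leq\frac{1}{[k(y):\Q]}\sum_{y'}\log|\beta'|\leq-c_{3}Tj^{3}+O(Tj^{2})
\end{align*}
with $c_{3}>0$. For large $j_{0}$, this contradicts $h(\beta)\ll Tj^{2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homog}]
Assume \eqref{relation} and take $j_{0}$ large. We have $\mu_{j_{0}}(Z_{j_{0}})=1$, so Proposition \ref{extrapolation} gives $\mu_{j}(Z_{j})\geq1/2$ for all $j\geq j_{0}$. Every $Z_{j}$ lies in the zero locus of $P$. By Lemma \ref{sections} (2), this locus does not contain the image of $\Phi$. This contradicts Proposition \ref{dense}.
\end{proof}

\section{Proof of Main Theorems}

\begin{proof}[Proof of Theorem \ref{main3}]
Suppose that $\beta:=(\lambda,\gamma)$ is algebraic. Choose a positive integer $c\neq-(\gamma,\gamma)$. Let $V':=V\oplus Ev_{0}$, where $Ev_{0}$ has Hodge type $(0,0)$ and $(v_{0},v_{0})=c$. This is again an $E$-structure of K3 type over $\Qb$: we replace $A$ by its product with a power of an elliptic curve, and realize $Ev_{0}$ by endomorphisms of the new factor. Put
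\begin{align*}
\gamma':=\gamma+v_{0},\qquad\lambda':=\lambda-(\beta/c)v_{0}\in V'_{\dR}.
\end{align*}
Then $(\gamma',\gamma')\neq0$, $\lambda'\neq0$ and $(\lambda',\gamma')=0$. A small open subgroup of the Galois group fixes $v_{0}$. It does not fix $\gamma$, because $V_{\fl}$ is irreducible of dimension at least $2$. So the span of the orbit of $\gamma'$ contains a nonzero vector $\sigma\gamma-\gamma\in V_{\fl}$. It therefore contains $V_{\fl}$, and then all of $V'_{\fl}$. This contradicts Theorem \ref{homog}.
\end{proof}

We now return to modular curves.

\begin{thm}\label{hodge}
Let $g$ be a normalized newform of weight $2$ without complex multiplication. Then no nonzero class of type $(0,1)$ in $H_{g}$ is algebraic.
\end{thm}

\begin{proof}
Let $N$ be the level of $g$. Let $M\subset H^{1}(X_{1}(N)(\C),\Q)$ be the direct summand whose complexification is the sum of the eigenspaces of the Galois conjugates of $g$. It has dimension $2$ over $F_{g}$. Let $\dagger$ denote the adjoint for the cup product. Since $T_{n}^{\dagger}=\langle n\rangle^{-1}T_{n}$ for $n$ prime to $N$, it induces complex conjugation on $F_{g}$. Let $E$ be the maximal totally real subfield of $F_{g}$, and put
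\begin{align*}
V:=\{v\in\End_{F_{g}}(M):\tr v=0,\ v^{\dagger}=-v\},\qquad(v,w):=-\tr(vw),
\end{align*}
where traces are taken over $F_{g}$. Then $V\otimes_{E}F_{g}=\mathfrak{sl}_{F_{g}}(M)$. Indeed, if $F_{g}=E$, the condition $v^{\dagger}=-v$ follows from $\tr v=0$. Otherwise $-\dagger$ is a conjugate-linear involution of $\mathfrak{sl}_{F_{g}}(M)$. The form takes values in $E$, and restriction identifies $V_{\C}$ with $\mathfrak{sl}(H_{g})$, compatibly with the de Rham $\Qb$-structures.

Every eigenspace of $F_{g}$ has Hodge numbers $(1,1)$, so $V$ has Hodge numbers $(1,1,1)$ at each real place of $E$. The real points of the $(0,0)$-part are spanned by the complex structure, on which the form is positive. The real points of its complement anticommute with the complex structure. They are thus self-adjoint for the positive definite form of the polarization, and $(\ ,\ )$ is negative definite on them. Hence $V$ is an $E$-structure of K3 type over $\Qb$, with $A=J_{1}(N)$.

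By K. Ribet \cite[Proposition 4.4 and Theorem 4.5]{Ri}, the two-dimensional Galois representations of $g$ remain irreducible and non-abelian on every open subgroup, because $g$ does not have complex multiplication. The Zariski closure of the image of such a subgroup therefore contains $\operatorname{SL}_{2}$. So $V_{\fl}$, which is a form of the adjoint representation, satisfies the hypothesis of Theorem \ref{main3}.

Let $\gamma$ be the involution of $M$ induced by complex conjugation on $X_{1}(N)(\C)$. It commutes with the Hecke operators and changes the sign of the cup product, so $\gamma^{\dagger}=-\gamma$. It exchanges $[\omega_{g}]$ and $[\overline{\omega_{g^{*}}}]$, so it has trace $0$. Thus $0\neq\gamma\in V$.

Let $\lambda\in\mathfrak{sl}(H_{g})$ act by $1$ on $[\omega_{g}]$ and by $-1$ on $[\overline{\omega_{g^{*}}}]$. Then $(\lambda,\gamma)=0$. If a nonzero multiple of $[\overline{\omega_{g^{*}}}]$ were algebraic, then $\lambda$ would belong to $V_{\dR}$, contrary to Theorem \ref{main3}.
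\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By \eqref{class}, $[dF^{+}]$ is a nonzero class of type $(0,1)$ in $H_{g^{*}}$. The newform $g^{*}$ does not have complex multiplication, so this class is not algebraic by Theorem \ref{hodge}. Hence the number $\alpha$ in Proposition \ref{dictionary} (2) is transcendental. The theorem follows from $na^{+}(n)-\alpha\,\overline{a_{g}(n)}\in\Qb$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
If $F$ is on $\Gamma(N)$, then $F(N\tau)$ is on $\Gamma_{1}(N^{2})$, and we apply Proposition \ref{dictionary} (1) to it. Each $\overline{c_{g,d}}\,[\overline{\omega_{g}}]$ is an algebraic class of type $(0,1)$ in $H_{g^{*}}$. By Theorem \ref{hodge}, $c_{g,d}=0$ unless $g$ has complex multiplication.
\end{proof}

\begin{remark}
In the proof of Theorem \ref{hodge}, we may instead take the algebraic endomorphism $\lambda(x)=\frac{1}{2\pi i}\big(\int x\wedge\omega_{g^{*}}\big)[\omega_{g}]$. Then $(\lambda,\gamma)=-4\pi\int_{X_{1}(N)}|g|^{2}\,dx\,dy$. Theorem \ref{main3} thus also shows that $\pi\|g\|^{2}$ is transcendental for every normalized newform $g$ of weight $2$ without complex multiplication.
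\end{remark}

\end{document}
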